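# Specializing the Mordell–Lang theorem in abelian schemes over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Amoroso, Masser and Zannier proved that the elements of a constant-free finitely generated group of sections of a torus meet a given subvariety either identically or over parameters of bounded height. They asked whether the same holds in families of abelian varieties. We prove that it does when the ground field is a complex function field. Over a curve, we treat every abelian scheme without constant part, every subvariety, and groups of finite rank. Over a base of any dimension $d$, we bound the heights of the components of the intersections, off a fixed closed subset, for families of maximal variation with relative dimension at least $d$ and endomorphism ring $\mathbb Z$. The original question, over number fields, is not settled here.

## 1. Introduction

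Throughout, $K=\mathbb C(B)$ is the function field of a smooth projective curve, and $S$ is a smooth geometrically irreducible quasi-projective $K$-variety of dimension $d\ge1$. We put $F=K(S)$ and consider an abelian scheme $\pi:\mathcal A\to S$ whose generic fiber $A$ has dimension $g$. We say that $A$ has *no constant part* if no nonzero abelian subvariety of $A_{\bar F}$ is defined over $\bar K$. In that case $\Gamma=\mathcal A(S)$ is finitely generated.

### 1.1. Scenario one

Consider a one-parameter family of curves. By Silverman's theorem [Si], $\Gamma$ injects into the Jacobian of every fiber of large height. This does not say which specialized sections land on the curve. Our first result does.

**Theorem A.** *Let $d=1$. Let $\mathcal X\to S$ be a smooth projective family of curves of genus at least $2$ with a section, and suppose that its Jacobian $\mathcal A$ has no constant part. There are finitely many multisections of $\mathcal X$ and a constant $c$ with the following property. If $s\in S(\bar K)$ has height greater than $c$ and $\operatorname{rank}\mathcal A_s(K(s))=\operatorname{rank}\Gamma$, then every point of $\mathcal X_s(K(s))$ lies on one of these multisections.*

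The degree of $s$ over $K$ is unrestricted.

### 1.2. Scenario two

A *division multisection* is an irreducible component of $[m]^{-1}\gamma(S)$, where $\gamma\in\Gamma$ and $m\ge1$. The division multisections cut out, in each fiber, the division hull of the specialization of $\Gamma$.

**Theorem B.** *Let $d=1$, suppose that $A$ has no constant part, and let $\mathcal V\subseteq\mathcal A$ be closed. There is a constant $c$ such that $h(\pi(x))\le c$ for every division multisection $\mathcal Y\not\subseteq\mathcal V$ and every $x\in(\mathcal Y\cap\mathcal V)(\bar K)$.*

Thus, outside a set of bounded height, the Mordell–Lang intersection in a fiber is exactly the specialization of the generic one. A hypothesis on the constant part is needed. To see this, take for $S$ an elliptic curve with a point $P\in S(K)$ of positive canonical height. Then intersect the diagonal of $S\times S$ with the constant sections $nP$.

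### 1.3. Main result

For $d>1$ the intersections may have positive dimension. Choose a projective model $\bar T\to B$ of $S$, a very ample divisor $M$ on it, and a fiber $\Phi$. If $Z\subseteq S$ is closed and irreducible of dimension $z$, with closure $\bar Z$ in $\bar T$, its *normalized height* is
$$h(Z)=\frac{M^{z+1}\cdot\bar Z}{M^z\cdot\Phi\cdot\bar Z}.$$
On closed points this is a Weil height.

**Theorem C.** *Suppose that $\operatorname{End}(A_{\bar F})=\mathbb Z$, that $g\ge d$, and that the period map of $\mathcal A/S$ is generically finite onto its image. Let $\mathcal V\subseteq\mathcal A$ be closed. There are a closed subset $S'\subsetneq S$ and a constant $c$ with the following property. For every $\sigma\in\Gamma$ with $\sigma(S)\not\subseteq\mathcal V$, every irreducible component $Z$ of $\sigma^{-1}(\mathcal V)$ either lies in $S'$ or satisfies $h(Z)\le c$.*

There is no condition on the dimension or the geometry of $\mathcal V$.

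### 1.4. Previous work and the question of Amoroso–Masser–Zannier

When $\mathcal V$ is the zero section, such statements are specialization theorems. For a curve as base, they are due to Silverman [Si] and, in tori, to Bombieri–Masser–Zannier [BMZ]. Ge [Ge, Theorem A] treats bases of higher dimension over number fields.

Amoroso–Masser–Zannier [AMZ] allowed an arbitrary $\mathcal V$ in a torus over a curve, extending a special case due to Beukers [Be]. In §2.3 of their paper they ask for the abelian analogue, and point out that it is open even for one pencil of curves of genus $2$. For constant families, Rémond's generalized Vojta inequality [Re] is available. It relies on a product structure that a varying family lacks.

The bounded height theorems of Habegger [Ha] and Ge do not cover general $\mathcal V$ either. They would have to be applied to the fiber product of $\mathcal V$ with the generating sections, which is degenerate; compare [AMZ, §2.2].

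Recent work on the Zilber–Pink conjecture, such as [BCGT] and [OAI], concerns unlikely intersections. Our theorems include hypersurfaces $\mathcal V$, for which the intersections are likely and in general Zariski dense. To our knowledge they are the first general results of this kind for non-isotrivial families. The proofs differentiate along $B$, and so do not apply over number fields.

### 1.5. Outline of the strategy

Let $\sigma$ have large norm $n$, so that $\sigma^{-1}(\mathcal V)$ is defined by equations of degree about $n^2$. Suppose that a component $Z$ has large height. Bézout's theorem then forces $Z$ to have small degree over $K$. It therefore satisfies one equation of degree $o(n^2)$.

Let $W\supseteq Z$ be cut out by as many independent small equations as possible. On $W$, the logarithmic derivative of $\sigma$ is small, while $\sigma$ itself is large. The second assertion uses Ge's positivity theorem for real homomorphisms and the compactness argument of [Ha, Ge]. Buium's method [Bu] then shows that $\sigma|_W$ satisfies no algebraic relation with small coefficients. In particular $W\ne Z$.

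This independence also lets us construct a nonzero function on $W$ that vanishes to high order along $Z$. The construction is modeled on Yamanoi's use of jets in Nevanlinna theory [Ya]. Multiplier ideals, used as in [EV], turn that function into one more small equation, which is a contradiction.

For Theorem B, adjunction and the Hodge index theorem replace the small equations. Division multisections of bounded norm are handled by the geometric Bogomolov theorem.

### 1.6. Plan of the paper

- §2 fixes models, heights and the universal vector extension.
- §3 contains the differential algebra.
- §4 proves a uniform height inequality for sections.
- §5 constructs small equations.
- §6 proves Theorem C.
- §7 proves Theorems B and A.

### Notations and conventions

1. The letter $c$ denotes a positive constant that depends only on the fixed data and may change from line to line.
2. We fix a norm $|\cdot|$ on $\Gamma_{\mathbb R}$.
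3. In §§6–7 objects are indexed by a set carrying an ultrafilter, and we omit the index. Limits, $o(\cdot)$ and "almost always" refer to that ultrafilter.

## 2. Preliminaries on abelian schemes

### 2.1. Models

We may shrink $S$ and change its model. Indeed, on a common resolution each of two polarizations is bounded by a multiple of the other, up to an effective divisor. The two normalized heights are therefore comparable off a fixed proper closed subset.

So we may spread $\mathcal A$ out to an abelian scheme over a smooth affine complex variety $T$ with $\mathbb C(T)=F$, and arrange the following.

- $T$ is open in a smooth projective $\bar T\to B$. The boundary has simple normal crossings and is the support of a very ample effective divisor $M$. It contains the fiber $\Phi$ over a point $\beta\in B$.
- There are $y_0,\dots,y_d\in\mathcal O(T)$ whose differentials form a basis of $\Omega_T$, where $y_0\in K$ has its only pole at $\beta$. The dual vector fields are $\partial_0,\dots,\partial_d$.
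- $\mathcal A$ is embedded in a projective space over $T$ by sections $X_l$ of a symmetric rigidified line bundle $L$. The charts $\mathcal A_l=\{X_l\neq0\}$ are affine.
- The elements of $\Gamma$ are sections over $T$.

### 2.2. Heights

A *polarized field* is a field $E=\mathbb C(W)$, where $W$ is normal and projective of dimension $w+1\geq 1$ and carries an ample divisor $H$. Prime divisors, weighted by their $H$-degrees, satisfy the product formula. They define a height $h$ on $\bar E$ and on projective spaces over $\bar E$.

For $t\in T(E)$ and a divisor $D$ on $\bar T$, put $h_D(t)=t^*D\cdot H^w$. If $D$ is effective and supported in the boundary, then
$$h(f(t))\le h_D(t)\qquad(f\in H^0(\bar T,D)).\tag{2.1}$$
The Silverman–Tate argument [Si, Theorem A] gives, with $c$ independent of $E$,
$$|\hat h(x)-h(x)|\le c\,h_M(t)\qquad(x\in\mathcal A_t(E)).\tag{2.2}$$
There is no additive constant, because all the data are defined over $\mathbb C$. Applying (2.2) to generators of $\Gamma$ gives
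$$\hat h(\lambda(t))\le c|\lambda|^2h_M(t)\qquad(\lambda\in\Gamma_{\mathbb R}).\tag{2.3}$$

Finally, let $j_1,\dots,j_d\in F$ be algebraically independent over $K$. Then $F$ is algebraic over $\mathbb C(y_0,j_1,\dots,j_d)$. So for $t$ in a fixed dense open subset,
$$h_M(t)\le c\Big(h_\Phi(t)+\sum_l h(j_l(t))\Big).\tag{2.4}$$

### 2.3. The universal vector extension

Let $\mathcal G\to\mathcal A$ be the universal vector extension; see [MM, Bo] for the following facts. After shrinking $T$, it is a $\mathbb G_a^g$-torsor, trivial over each $\mathcal A_l$. No proper algebraic subgroup of a geometric fiber $\mathcal G_t$ maps onto $\mathcal A_t$. There is an integrable connection compatible with the group law, which lifts each vector field $\xi$ on $T$ to a vector field $\nabla_\xi$ on $\mathcal G$.

Fix generators $P_k$ of $\Gamma$. Since $T$ is affine, they have lifts $\tilde P_k\in\mathcal G(T)$. For each $\sigma\in\Gamma$ choose an expression $\sigma=\sum n_kP_k$, and put $\tilde\sigma=\sum n_k\tilde P_k$.

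The *logarithmic derivative* $\ell_\xi(\tilde\sigma)=d\tilde\sigma(\xi)-\nabla_\xi$ lies in $\operatorname{Lie}(\mathcal G/T)$ and is additive in $\tilde\sigma$. The vector field
$$\xi^\sigma=\nabla_\xi+\sum_k n_k\,\ell_\xi(\tilde P_k)\tag{2.5}$$
is the translate of $\nabla_\xi$ by $\tilde\sigma$. It is therefore tangent to $\tilde\sigma(T)$.

**Lemma 2.1.** *Let $\sigma\in\Gamma$ with $|\sigma|\ge1$, and let $\eta$ be a scheme-theoretic point of $T$. There is a homomorphism $\tau:\sigma^*L\to\mathcal O_T$, invertible at $\eta$, such that for all $D\geq1$ and $\theta\in H^0(\mathcal G,L^D)$,*
$$\tau^D(\tilde\sigma^*\theta)\in H^0\big(\bar T,\lceil cD|\sigma|^2+c_\theta\rceil M\big).$$
*Here $c_\theta$ depends on $\theta$ but not on $\sigma$ or $\eta$.*

*Proof.* Extend $\sigma^*L$ to a line bundle $\mathcal L$ on $\bar T$ that the $X_l(\sigma)$ generate in codimension one. Its degree $\delta$ is the height of $\sigma$ over the polarized field $F$. So $\delta\le c|\sigma|^2$ by (2.2) and (2.3).

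An effective divisor of degree $\delta$ on a smooth projective variety is cut out, as a scheme, by hypersurfaces of degree $\delta$, namely the cones over its general linear projections. Hence $\mathcal O(\delta M)\otimes\mathcal L^{-1}$ is globally generated. Let $\tau$ be a section that does not vanish at $\eta$.

It remains to bound the poles of $\tilde\sigma^*\theta$, viewed as a section of $\mathcal L^D$, along each boundary component. Call a chart $\mathcal A_l$ *good* for $x\in A(F)$ if all the $(X_k/X_l)(x)$ are regular along that component. Let $u_l:\mathcal G|_{\mathcal A_l}\to\mathbb G_a^g$ be a trivialization.

The expression $u_{l''}(\tilde x+\tilde x')-u_l(\tilde x)-u_{l'}(\tilde x')$ depends only on $x$ and $x'$. It is a polynomial over $\mathcal O(T)$ in the affine coordinates of $x$, $x'$ and $x+x'$. So its pole order is bounded whenever the three charts are good. By the ultrametric inequality and induction on word length, $u_l(\tilde\sigma)$ has pole order bounded independently of $\sigma$ in every good chart. Since $\theta/X_l^D$ is a polynomial over $\mathcal O(T)$ in $u_l$ and the $X_k/X_l$, the lemma follows. ∎

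## 3. Differential algebra of $\mathcal G$

Let $(\mathcal U,\partial)$ be a differential field whose constants contain $\mathbb C$. Let $\Bbbk\supseteq\mathbb C$ be an algebraically closed differential subfield, and let $t\in T(\Bbbk)$.

The connection extends $\partial$ to a derivation $\nabla$ of the structure sheaf of $G=\mathcal G_t$. It also defines a homomorphism $\ell:G(\mathcal U)\to\operatorname{Lie}G\otimes\mathcal U$. We have $\ell(y)=v$ exactly when $\partial(f(y))=((\nabla+v)f)(y)$ for all local functions $f$.

Call $\mathcal A_t$ *moving* if it has no nonzero subquotient that descends to the constants of a differentially closed extension of $\Bbbk$. This holds if every simple factor, with some polarization, has a moduli point whose derivative is nonzero.

The next result belongs to Buium's circle of ideas [Bu]. We give the jet argument of Pillay and Ziegler [Pi, PZ].

**Proposition 3.1.** *Suppose that $\mathcal A_t$ is moving. Let $\tilde x\in G(\mathcal U)$ have image $x\in\mathcal A_t(\mathcal U)$, and suppose that $\ell(\tilde x)$ is defined over $\Bbbk$. Then the Zariski closure of $x$ over $\Bbbk$ is a translate of an abelian subvariety. If it is all of $\mathcal A_t$, then $\tilde x$ is a generic point of $G$ over $\Bbbk$.*

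*Proof.* Put $v=\ell(\tilde x)$. Let $X$ be the closure of $\tilde x$ over $\Bbbk$, and let $H$ be its stabilizer. The ideal of $X$ is stable under $\nabla+v$. We may take $\mathcal U$ differentially closed, with constants $\mathcal C$. Then $X^\sharp=\{y\in X(\mathcal U):\ell(y)=v\}$ is Zariski dense in $X_{\mathcal U}$. For $y\in X^\sharp$, the ideal of $X-y$ is stable under $\nabla$.

The derivation $\nabla$ acts on $J_\nu=(\mathcal O_{G,0}/\mathfrak m^\nu)\otimes\mathcal U$. This space has a horizontal basis, and the stable subspaces are those defined over $\mathcal C$ in that basis. Let $\gamma_\nu(y)\subseteq J_\nu$ be the image of the ideal of $X-y$. This defines a rational map $\gamma_\nu$ from $X_{\mathcal U}$ to a Grassmannian.

Since $X$ is irreducible, the $\gamma_\nu(y)$ for all $\nu$ determine $X-y$, and hence determine $y$ modulo $H$. The fields generated by the $\gamma_\nu$ form an increasing chain in $\mathcal U(X)$, which must stabilize. So for large $\nu$, the map $\gamma_\nu$ induces a birational map from $X/H$ to its image. That image contains a dense set of $\mathcal C$-points, coming from $X^\sharp$. Hence $X/H$ is birational to a variety over $\mathcal C$.

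Let $\bar H$ be the image of $H$ in $\mathcal A_t$. The map $X/H\to\mathcal A_t/\bar H$ factors through an Albanese variety defined over $\mathcal C$. It is therefore constant, because $\mathcal A_t$ is moving. Thus the image of $X$ in $\mathcal A_t$ is a translate of $\bar H^0$. If it is $\mathcal A_t$, then $H$ maps onto $\mathcal A_t$, so $H=G$ and $X=G$. ∎

## 4. Nondegeneracy

We use the geometric adelic line bundles of Yuan–Zhang [YZ]. The bundle $L$ has a nef invariant extension $\tilde L$, whose height function is $\hat h$ [YZ, §6.1]. For nef bundles on a variety of dimension $k$, Siu's inequality
$$\operatorname{vol}(\mathcal N_1-\mathcal N_2)\ge\mathcal N_1^k-k\,\mathcal N_1^{k-1}\mathcal N_2$$
holds [YZ, Theorem 5.2.2].

**Lemma 4.1.** *Let $X\to T$ be a morphism from an irreducible quasi-projective complex variety that dominates $B$. Suppose that the generic fiber $X_K$ has dimension $k\ge1$. Let $\mathcal N$ be a nef adelic $\mathbb Q$-line bundle on $X$, and let $\epsilon>0$ be a rational number with*
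$$[\mathcal N^k]_{X_K}>k\epsilon\,[\mathcal N^{k-1}M]_{X_K}.$$
*Then there are a constant $c$ and a dense open $X^\circ\subseteq X$ such that $h_{\mathcal N}\ge\epsilon h_M-c\,h_\Phi$ on $X^\circ(E)$ for every polarized field $E$.*

*Proof.* We have $\Phi^2=0$, and intersection with $\Phi$ computes intersection numbers on $X_K$. Siu's inequality gives
$$\frac{\operatorname{vol}(\mathcal N+c\Phi-\epsilon M)}{k+1}\ge c\big([\mathcal N^k]_{X_K}-k\epsilon[\mathcal N^{k-1}M]_{X_K}\big)-\epsilon[\mathcal N^kM]_X .$$
This is positive for large $c$. A multiple of $\mathcal N+c\Phi-\epsilon M$ then has a nonzero effective section. The corresponding height is non-negative wherever that section does not vanish. ∎

**Proposition 4.2.** *Assume the hypotheses on $\mathcal A$ of Theorem B or of Theorem C. There are $\epsilon,c>0$ and a dense open $U\subseteq T$ such that*
$$\hat h(\lambda(t))\ge|\lambda|^2\big(\epsilon h_M(t)-c\,h_\Phi(t)\big)$$
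*for all $\lambda\in\Gamma_{\mathbb R}$, all polarized fields $E$ and all $t\in U(E)$.*

*Proof.* Extend $\lambda\mapsto\lambda^*\tilde L$ quadratically to $\Gamma_{\mathbb R}$. We first show that
$$[(\lambda^*\tilde L)^d]_S>0\qquad(\lambda\ne0).\tag{4.1}$$
If $d=1$, the left side is the canonical height of $\lambda$ over $\bar K(S)$. This is positive definite on $\Gamma_{\mathbb R}$, since $A$ has no constant part [La, Chapter 6].

In the setting of Theorem C, identify $\bar K$ with $\mathbb C$ as abstract fields, and add a level structure. A basis of $\Gamma_{\mathbb Q}$ consisting of $\rho$ sections defines a subvariety $\mathcal P\subseteq\mathcal A^\rho$. It lies in no proper group subscheme, because $\operatorname{End}(A_{\bar F})=\mathbb Z$. The coordinates of $\lambda$ define a surjective real homomorphism from $\mathcal A^\rho$ to $\mathcal A$.

Ge's results [Ge, Theorems 5.7 and 5.9, Corollary 6.14] say the following. If (4.1) fails, then there is an abelian subscheme $\mathcal B\subseteq\mathcal A^\rho$, of relative dimension $g'$, such that the image of $\mathcal P$ under the map from $\mathcal A^\rho/\mathcal B$ to the universal abelian variety has dimension less than
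$$d-\max\{0,\,g'-(\rho-1)g\}.$$
If $\mathcal B\neq\mathcal A^\rho$, the quotient is isogenous to a power of $\mathcal A$, so that image has dimension $d$. If $\mathcal B=\mathcal A^\rho$, we get $0<d-g$. Both are impossible, and (4.1) follows.

By continuity, a single $\epsilon_0>0$ satisfies the hypothesis of Lemma 4.1 for $X=T$ and all $\mathcal N=\gamma^*\tilde L$ with $\gamma\in\Gamma_{\mathbb Q}$ and $\frac12\le|\gamma|\le2$. By (2.3), we can choose finitely many such $\gamma$ so that each unit vector $\lambda$ satisfies $\hat h((\lambda-\gamma)(t))\le\frac14\epsilon_0h_M(t)$ for one of them. Intersect the open sets given by Lemma 4.1, and use
$$\hat h(\lambda(t))\ge\tfrac12\hat h(\gamma(t))-\hat h((\lambda-\gamma)(t)).$$
Homogeneity completes the proof. ∎

## 5. Equations of small size

Let $e$ be a large integer, so that $M_e=M+e\Phi$ is very ample. We say that $f\in\mathcal O(T)$ has *size at most $a$* if $f\in H^0(\bar T,aM_e)$. Sizes add under multiplication, and each $\partial_j$ increases the size by at most $c$. The constants in this section do not depend on $e$.

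Let $Z\subseteq T$ be closed and irreducible of codimension $q\ge1$. Suppose that $Z$ dominates $B$, and let $\eta$ be its generic point. For $1\le j\le q$, let $a_j(Z)$ be the least $a$ for which there are $j$ functions of size at most $a$ that vanish on $Z$ and have independent differentials at $\eta$.

We write $\mathcal J(\mathfrak a^\kappa)$ for multiplier ideals [Laz, Chapter 9].

**Lemma 5.1.** *Let $\mathfrak a\ne0$ be an ideal generated by functions of size at most $\alpha$, and let $\kappa>0$ be rational. Suppose that the zero locus of $\mathcal J(\mathfrak a^\kappa)$ contains $Z$ and has codimension at least $j$ at $\eta$. Then $a_j(Z)\le c(\kappa\alpha+1)$.*

*Proof.* Lower $\kappa$ to the log canonical threshold of $\mathfrak a$ at $\eta$. The zero locus of $\mathcal J=\mathcal J(\mathfrak a^\kappa)$ can only shrink, and it still contains $Z$. Moreover $\mathcal J$ is now radical near $\eta$.

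Extend $\mathfrak a$ to $\bar T$ using its generators in $H^0(\bar T,\alpha M_e)$. For $a\geq\kappa\alpha+c$, the divisor $(a-\kappa\alpha)M_e-K_{\bar T}-(d+1)M$ is ample. Nadel vanishing and Castelnuovo–Mumford regularity then show that $\mathcal J$ is generated by functions of size at most $a=\lceil\kappa\alpha+c\rceil$.

Let $j'\ge j$ be the codimension of the zero locus of $\mathcal J$ at $\eta$. If the Jacobian matrix of the generators has rank at least $j'$ at $\eta$, we are done. This is always so when $j'=q$, because $\mathcal J$ is then the maximal ideal at $\eta$.

Otherwise, add the $j'\times j'$ minors of that matrix to the generators. The resulting ideal $\mathfrak b$ vanishes on $Z$ and is generated in size at most $c(a+1)$. Since $\mathcal J$ is radical, $\mathfrak b$ vanishes on no component of codimension $j'$ through $\eta$. As $q\leq d$, the zero locus of $\mathcal J(\mathfrak b^d)$ contains $Z$, and it has codimension greater than $j'$ at $\eta$. Descending induction on $j$ completes the proof. ∎

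**Lemma 5.2.** *Let $\sigma\in\Gamma$ satisfy $n=|\sigma|\ge1$ and $\sigma(T)\not\subseteq\mathcal V$. Suppose that $Z$ is a component of $\sigma^{-1}(\mathcal V)$ and that $e=\lfloor h(Z_K)\rfloor$. Then*
$$a_1(Z)\le c\,(n^2e^{-1/q}+1).$$

*Proof.* Put $z=d-q$. Apply Lemma 2.1 to a finite set of equations of $\mathcal V$. It shows that $Z$ is a component of the common zero locus of some sections of $\lceil cn^2\rceil M$. Bézout's inequality gives $M^{z+1}\cdot\bar Z\le cn^{2q}$. By the choice of $e$,
$$M_e^{z+1}\cdot\bar Z\le(z+2)\,M^{z+1}\cdot\bar Z\le cn^{2q}.$$
A projective variety spans a linear space of dimension less than the sum of its degree and its dimension. So the functions of size at most $a$ restrict to a space of dimension at most $ca^{z+1}n^{2q}$ on $Z$.

On $T$, these functions include the monomials $y_0^{k_0}\cdots y_d^{k_d}$ with $k_0\le ae/c$ and $k_1+\dots+k_d\le a/c$. They therefore form a space of dimension at least $ea^{d+1}/c$. Hence some nonzero $f$ of size at most $c(n^2e^{-1/q}+1)$ vanishes on $Z$. Apply Lemma 5.1 with $\mathfrak a=(f)$ and $\kappa=j=1$. ∎

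## 6. Proof of the main theorem

### 6.1. Negligible functions

Suppose that Theorem C fails. Then the set of pairs $(\sigma,Z)$ carries an ultrafilter along which $h(Z)\to\infty$ and $Z$ escapes every proper closed subset of $S$. Bounded subsets of $\Gamma$ are finite, so $n=|\sigma|\to\infty$.

Replace $\mathcal V$ by the smallest closed subset that almost always contains $\sigma(Z)$. It is irreducible and dominates $S$, and $Z$ is still a component of $\sigma^{-1}(\mathcal V)$. Choose the model of §2 so that $\mathcal V$ is flat over $T$.

Put $e=\lfloor h(Z)\rfloor$, and from now on let $Z$ denote the closure in $T$. We may assume that its codimension $q$ is constant. Since $\mathcal A$ is smooth,
$$q\le\operatorname{codim}\mathcal V.\tag{6.1}$$

Call an indexed family of functions on $T$ *negligible* if its size is $o(n^2)$. The negligible functions form a ring $\mathcal R$ that is stable under the $\partial_j$. It contains $\mathcal O(T)$ and all families of complex numbers.

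Let $r\le q$ be the largest integer with $a_r(Z)=o(n^2)$. Lemma 5.2 gives $r\ge1$. Choose $f_1,\dots,f_r\in\mathcal R$ that vanish on $Z$ and have independent differentials at $\eta$. Let $W$ be the component of their zero locus that contains $Z$. It is smooth at $\eta$ and has dimension $w+1$, where $w=d-r$.

Since $Z$ dominates $B$, the forms $dy_0,df_1,\dots,df_r$ are independent at $\eta$. After renumbering $y_1,\dots,y_d$, the determinant $\Delta=\det(\partial_kf_l)_{k>w}$ does not vanish at $\eta$. Cramer's rule gives commuting vector fields
$$\xi_j=\partial_j+\sum_{k>w}\frac{g_{jk}}{\Delta}\,\partial_k\qquad(0\le j\le w,\ g_{jk}\in\mathcal R)$$
that kill all the $f_l$. In particular they are tangent to $W$.

Let $\mathcal U$ be the ultraproduct of the algebraic closures of the fields $\mathbb C(W)$. Let $\Bbbk_0\subseteq\mathcal U$ be the fraction field of the image of $\mathcal R$, and let $\Bbbk$ be its algebraic closure. Both are stable under the $\xi_j$. The generic points of the varieties $W$ define a point $t\in T(\Bbbk_0)$, which lies over the generic point of $T$.

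**Proposition 6.1.** *The point $\tilde\sigma(t)$ is a generic point of $\mathcal G_t$ over $\Bbbk$.*

*Proof.* Polarize $\mathbb C(W)$ by $M_e$. We claim that
$$e\,h_\Phi(t)\le h_M(t).\tag{6.2}$$
If $w\ge1$, this follows from $M\cdot M_e^w\cdot\bar W\ge we\,\Phi\cdot M^w\cdot\bar W$. If $w=0$, then $W=Z$, and it follows from the choice of $e$.

By (2.1) and (6.2), every element of $\Bbbk$ has height $o(n^2h_M(t))$. On the other hand, $e\to\infty$. So Proposition 4.2 and (2.2) give $h(\sigma(t))\ge n^2h_M(t)/c$ almost always. Hence $\sigma(t)$ is not defined over $\Bbbk$.

Take $\partial=\xi_1$ if $w\ge1$, and $\partial=\xi_0$ if $w=0$. The hypothesis on the period map provides moduli functions $j_1,\dots,j_d\in F$ that are algebraically independent over $K$. Some $\partial(j_l(t))$ is nonzero:

- If $w\ge1$, then $\partial y_0=0$ and $\partial y_1=1$, while $y_1$ is algebraic over $\mathbb C(y_0,j_1,\dots,j_d)$.
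- If $w=0$, the $j_l$ would otherwise be constant on the curve $Z$. This contradicts (2.4) and (6.2).

So the simple abelian variety $\mathcal A_t$ is moving. Also $\ell(\tilde\sigma(t))=\sum n_k\ell(\tilde P_k(t))$ is defined over $\Bbbk$, because the $n_k$ are negligible. By Proposition 3.1, the closure of $\sigma(t)$ over $\Bbbk$ is a translate of an abelian subvariety. It is not a point, so it is $\mathcal A_t$. The second part of that proposition now applies. ∎

If $r=q$, then $W=Z$ and $\sigma(t)\in\mathcal V_t$, contrary to Proposition 6.1. So $p=q-r$ satisfies $1\le p\le q-1$.

### 6.2. An osculating hypersurface

**Proposition 6.2.** *For every large integer $D$ there are an integer $N\ge D^{1+1/p}/c$ and a family of functions $\varphi$ of size at most $cDn^2+o(n^2)$ with the following property. Almost always, $\varphi|_W$ is nonzero and vanishes to order at least $N$ along $Z$. Here $c$ does not depend on $D$.*

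*Proof.* Since $Z$ dominates $B$, the fields $\xi_1,\dots,\xi_w$ span the normal space of $Z$ in $W$ at $\eta$. After renumbering, $\xi_1,\dots,\xi_p$ form a basis of it. By (2.5), their lifts $\xi_j^\sigma$ define commuting derivations of the structure sheaf of $G=\mathcal G_t$, viewed over $\Bbbk_0$. These extend the derivations $\xi_j$ of $\Bbbk_0$.

By (6.1) we have $\dim\mathcal V_t\le g-p-1$. So we can choose $N\ge D^{1+1/p}/c$ with
$$N^p\,h^0(\mathcal V_t,L^D)<h^0(\mathcal A_t,L^D).\tag{6.3}$$
Let $\tilde{\mathcal V}\subseteq\mathcal G$ be the preimage of $\mathcal V$. We look for a nonzero $\theta\in H^0(G,L^D)$ such that, in every chart,
$$(\xi^\sigma)^\alpha(\theta/X_l^D)=0\ \text{ on }\tilde{\mathcal V}_t\qquad(\alpha\in\mathbb N^p,\ |\alpha|<N).\tag{6.4}$$

The functions of degree at most $R$ along the fibers of $G\to\mathcal A_t$ form a vector bundle on $\mathcal A_t$. It is an iterated extension of $\binom{R+g}{g}$ trivial line bundles. Since $H^1(\mathcal A_t,L^D)=0$, the sections $\theta$ of fiber degree at most $R$ form a space of dimension $\binom{R+g}{g}h^0(\mathcal A_t,L^D)$.

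Each $\xi_j^\sigma$ raises the fiber degree by at most a fixed integer $b$. Impose the conditions (6.4) in order of increasing $|\alpha|$. Once those of lower order hold, Leibniz's rule shows that the expression indexed by $\alpha$ is $\Bbbk_0$-linear in $\theta$. For the same reason, it glues to a section of $L^D$ on $\tilde{\mathcal V}_t$, of fiber degree at most $R+bN$. The total number of linear conditions is therefore at most
$$N^p\binom{R+bN+g}{g}h^0(\mathcal V_t,L^D).$$
By (6.3), a nonzero solution exists once $R$ is large.

By flat base change, $\theta=\sum c_k\theta_k$ for finitely many fixed $\theta_k\in H^0(\mathcal G,L^D)$ and some $c_k\in\Bbbk_0$. Clearing denominators, we may take the $c_k$ in $\mathcal R$. With $\tau$ as in Lemma 2.1, put
$$\varphi=\sum_k c_k\,\tau^D(\tilde\sigma^*\theta_k).$$
This has the required size. By Proposition 6.1, it is almost always nonzero on $W$.

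The conditions (6.4) amount to finitely many polynomial identities. So they almost always hold on the fiber of $\tilde{\mathcal V}$ over the generic point of $W$. By flatness, that fiber is dense in $\tilde{\mathcal V}\times_TW$. The functions in (6.4) are regular where $\Delta\neq0$, so they vanish at $\tilde\sigma(\eta)$.

Since $\xi_j^\sigma$ is tangent to $\tilde\sigma(T)$, it follows that $\xi^\alpha\varphi$ vanishes at $\eta$ for $|\alpha|<N$. As $\xi_1,\dots,\xi_p$ form a basis of the normal space, $\varphi|_W$ has order at least $N$ along $Z$. ∎

### 6.3. Proof of Theorem C

Fix $D$, and take $N$ and $\varphi$ as in Proposition 6.2. Put
$$I=(f_1,\dots,f_r),\qquad\mathfrak a=I^{Nr-1}\,(I+(\varphi))^{p+1}.$$

Complete $f_1,\dots,f_r$ to a regular system of parameters at $\eta$ by elements $u_1,\dots,u_p$. Let $\nu$ be the monomial valuation with $\nu(f_l)=N$ and $\nu(u_k)=1$. Its log discrepancy is $Nr+p$. Since $\varphi\in I+(u_1,\dots,u_p)^N$ at $\eta$, we have $\nu(\mathfrak a)/N=Nr+p$. Hence $\mathcal J(\mathfrak a^{1/N})$ vanishes on $Z$.

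Near $\eta$, this multiplier ideal is trivial off $W$. At the generic point of $W$ the function $\varphi$ is a unit, so there the ideal equals $\mathcal J(I^{r-1/N})$, which is also trivial. Its zero locus thus has codimension at least $r+1$ at $\eta$.

The ideal $\mathfrak a$ is generated in size at most $cDn^2+o(n^2)$. Lemma 5.1 gives
$$\limsup\frac{a_{r+1}(Z)}{n^2}\le\frac{cD}{N}\le cD^{-1/p}.$$
Since $D$ is arbitrary, $a_{r+1}(Z)=o(n^2)$. This contradicts the choice of $r$. ∎

## 7. Pencils

In this section $d=1$, so $T$ is a surface. A component $\mathcal Y$ of $[m]^{-1}\gamma(S)$ has a class $\lambda=\gamma/m\in\Gamma_{\mathbb Q}$.

### 7.1. A genus bound

**Lemma 7.1.** *Let $\mathcal Y\not\subseteq\mathcal V$ be a division multisection with $|\lambda|\ge1$. Let $x$ be a closed point of $\mathcal Y\cap\mathcal V$, let $E$ be its residue field, and put $t=\pi(x)\in T(E)$. Then*
$$2\operatorname{genus}(E)-2\le c\,\big(h_M(t)+|\lambda|^2h_\Phi(t)\big).$$

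*Proof.* Spread $\mathcal Y$ out to a connected finite étale cover of $T$, of degree $\delta$. Let $\bar Y$ be the minimal resolution of the normalization of $\bar T$ in this cover. That normalization has only Hirzebruch–Jung singularities. So the log canonical divisor of $\bar Y$ is the pullback of that of $\bar T$.

Let $\bar Z\subseteq\bar Y$ be the closure of $x$. Then $M\cdot\bar Z=h_M(t)$ and $\Phi\cdot\bar Z=h_\Phi(t)$. Since $\bar Z$ does not lie in the boundary, $K_{\bar Y}\cdot\bar Z\le c\,h_M(t)$.

From a fixed finite set of equations of $\mathcal V$, choose one that does not vanish on $\mathcal Y$. By (2.2) and (2.3), the generic point of $\mathcal Y$ has height at most $c\delta|\lambda|^2$ over its own function field, polarized by $M$. The zero divisor of the chosen equation contains $\bar Z$. Hence
$$h_M(t)\le c\,\delta|\lambda|^2.$$

On $\bar Y$ we have $\Phi^2=0$, $M^2\geq 0$ and $M\cdot\Phi\ge\delta$. The Hodge index theorem gives
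$$\bar Z^2\le\frac{2(M\cdot\bar Z)(\Phi\cdot\bar Z)}{M\cdot\Phi}\le c|\lambda|^2h_\Phi(t).$$
The adjunction formula completes the proof. ∎

### 7.2. Proof of Theorem B

We use induction on $g$, the case $g=0$ being trivial. Suppose that the theorem fails. Take an ultrafilter on the pairs $(\mathcal Y,x)$ along which $h(\pi(x))\to\infty$. In the notation of Lemma 7.1, this means that $h_\Phi(t)=o(h_M(t))$.

Replace $\mathcal V$ by the smallest closed subset that almost always contains $x$. We may pass to finite extensions of $K$ and $F$, lift the pairs, and make this replacement again. We may therefore assume that the generic fiber $V$ of $\mathcal V$ is geometrically irreducible, and that all abelian subvarieties of $A_{\bar F}$ are defined over $F$.

If $V$ is stable under a nonzero abelian subvariety, then $\mathcal V$ is the preimage of its image in the quotient. The induction hypothesis then gives a contradiction. So $V$ has finite stabilizer. Put $v=\dim V$.

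*Case 1: $v=0$.* Then $\mathcal V$ is a section $Q$, and $\hat h((\lambda-Q)(t))=0$. By Proposition 4.2, almost always $\lambda=Q$ in $\Gamma_{\mathbb Q}$. So $\mathcal Y-Q$ is a component of an étale torsion subscheme, and it meets the zero section. Hence $\mathcal Y=\mathcal V$, a contradiction.

*Case 2: $v>0$ and $\lambda$ has a limit in $\Gamma_{\mathbb R}$.* We use Zhang's difference map [Zh]. Fix $k>v+1$, and let $X$ be the image of $V^k$ in $A^{k-1}$ under $(x_i)\mapsto(x_i-x_k)_{i<k}$.

The abelian subvariety generated by $V-V$ has dimension at least $v+1$. The variety $X$ contains $0$ and generates the $(k-1)$-st power of that subvariety. Since $\dim X\le kv<(k-1)(v+1)$, the variety $X$ is not a coset. By the geometric Bogomolov theorem of Gao–Habegger [GH], $X$ has positive essential minimum over $\bar K(S)$. The essential minima of all translates of $V$ are therefore bounded below by one constant $\mu>0$.

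For $\lambda_0=\gamma_0/m_0\in\Gamma_{\mathbb Q}$, put $\mathcal N=m_0^{-2}([m_0]-\gamma_0)^*\tilde L$. Zhang's inequality over function fields [Gu, §4], applied to $V-\lambda_0$, gives
$$[\mathcal N^{v+1}]_{\mathcal V_K}\ge\mu\deg V.$$
On the other hand, $[\mathcal N^vM]_{\mathcal V_K}$ does not depend on $\lambda_0$. By Lemma 4.1 there is an $\epsilon>0$, independent of $\lambda_0$, such that almost always
$$\hat h((\lambda-\lambda_0)(t))=h_{\mathcal N}(x)\ge\epsilon h_M(t)-c(\lambda_0)h_\Phi(t).$$
When $\lambda_0$ is close enough to $\lim\lambda$, this contradicts (2.3).

*Case 3: $|\lambda|\to\infty$.* Put $H=|\lambda|^2h_M(t)$. By Lemma 7.1, $E$ has genus $o(H)$. For $\partial=d/dy_0$ and $u\in E$, counting the poles of $du$ and the zeros of $dy_0$ gives
$$h(\partial u)\le2h(u)+2\operatorname{genus}(E)+2h(y_0).$$
So the elements of height $o(H)$ in the ultraproduct of the fields $E$ form a differential subfield. Let $\Bbbk$ be its algebraic closure. Then $t\in T(\Bbbk)$.

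Every simple factor of $A$ has a moduli function that is transcendental over $K$. By (2.4), its value at $t$ is nonconstant. Hence $\mathcal A_t$ is moving.

Vector groups are uniquely divisible, so $x$ has a lift $\tilde x$ with $m\tilde x=\tilde\gamma(t)$. Then $\ell(\tilde x)=\sum(n_k/m)\,\ell(\tilde P_k(t))$ is defined over $\Bbbk$. By Proposition 3.1, the closure of $x$ over $\Bbbk$ is a translate of an abelian subvariety $A'$, and so $x+A'\subseteq V$.

Now $A'$ is defined over $F$, and $x$ is a generic point of $V$ over $F$. So $A'$ stabilizes $V$, whence $A'=0$. Thus $x$ is defined over $\Bbbk$, and $\hat h(x)=o(H)$ by (2.2). But $\hat h(x)=\hat h(\lambda(t))\ge H/c$ by Proposition 4.2. This contradiction proves Theorem B. ∎

### 7.3. Proof of Theorem A

Embed $\mathcal X$ in $\mathcal A$ using the given section. By the Mordell–Lang theorem for the generic fiber, $\mathcal X$ contains only finitely many division multisections.

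Let $s$ have large height. By Proposition 4.2, specialization at $s$ is injective on $\Gamma_{\mathbb Q}$. If the ranks agree, every point of $\mathcal A_s(K(s))$ therefore lies on a division multisection. For a point of $\mathcal X_s$, Theorem B with $\mathcal V=\mathcal X$ shows that this multisection is contained in $\mathcal X$. ∎

### 7.4. A conjecture

**Conjecture 7.2.** *Theorems B and C hold when $K$ is a number field.*

This includes the question of [AMZ] for abelian schemes without constant part. The main obstacle to transferring our proofs is the derivation $d/dy_0$, used in Proposition 6.1 when $w=0$ and in Case 3 above.
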